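\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\Ss}{\mathbb S}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\Tt}{\mathbb T}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Commuting vector fields on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The rank of a closed manifold is the largest number of commuting vector fields on it that are linearly independent at every point. We prove that the sphere $\Ss^m$ has rank at least two exactly when $m\equiv 3 \pmod 4$ and $m\ne 3$. We also prove that the ranks of spheres are unbounded, and agree up to a bounded factor with the maximal numbers of independent vector fields.
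\end{abstract}

\maketitle

\section{Introduction}

A \emph{commuting $k$-frame} on a manifold $M$ is a $k$-tuple $\xi=(\xi_1,\dots,\xi_k)$ of smooth vector fields which commute with one another and are linearly independent at every point. For $M$ closed, this amounts to a locally free action of $\RR^k$, and the largest possible $k$ is called the \emph{rank} of $M$. This invariant, and the problem of computing it, go back to Milnor (see, e.g., \cite{Lima,TV}).

Commuting frames sit between two kinds of objects whose existence on spheres is well understood. Write $m+1=2^v q$, with $q$ odd.
\begin{itemize}
\item \emph{Frames}, i.e., independent vector fields with no condition on their brackets. If $v=4c+d$ with $0\le d\le 3$, the maximal number of these on $\Ss^m$ is $8c+2^d-1$ (Adams \cite{Adams}). This number lies between $2v-1$ and $2v+1$.
\item \emph{Locally free torus actions}, i.e., commuting frames with periodic flows. The circle acts freely on each odd sphere, while no torus of higher dimension acts locally freely on a sphere (see, e.g., \cite{Bredon}).
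\end{itemize}
Hence $\Ss^m$ has rank $0$ for even $m$, and rank $1$ for $m\equiv 1\pmod 4$. Lima \cite{Lima} proved that $\Ss^3$, although parallelizable, has rank $1$. His theorem, like the classification results \cite{CR,RRW} that followed it, is about orbits of codimension one. For the remaining spheres $\Ss^7,\Ss^{11},\dots$ it has, to our knowledge, been open whether the rank is ever larger than one. Our first result answers this in every dimension.

\begin{thm}
\label{thm:two}
The sphere $\Ss^m$ admits a locally free action of $\RR^2$ if and only if $m\equiv 3\pmod 4$ and $m\geq 7$.
\end{thm}

It is the first case of a statement that holds for any number of vector fields:

\begin{thm}
\label{thm:main}
Let $k\geq 1$. If $m+1=2^k n$ for an integer $n\geq 2^{k-1}$, then $\Ss^m$ admits a locally free action of $\RR^k$.
\end{thm}

Taking $k=\lceil v/2\rceil$ or $k=v$, and comparing with Adams' theorem, we find the order of magnitude of the rank of every sphere:

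\begin{cor}
If $m+1=2^vq$, with $q$ odd, then
\[ v/2\ \le\ \rank \Ss^m\ \le\ 2v+1. \]
If moreover $q\geq 2^{v-1}$, then $\rank\Ss^m\geq v$.
\end{cor}

We do not determine the exact rank of the spheres in Theorem \ref{thm:two}. For instance, for $\Ss^{11},\Ss^{19},\Ss^{27},\dots$ our results leave the two values $2$ and $3$.

Our construction resembles the description of cosymplectic groupoids by Fernandes and Iglesias Ponte \cite{FI}. They show that the Reeb field of such a groupoid comes from a central section, which generates a bundle of abelian groups. For a proper, source connected groupoid whose leaf through the units is embedded, they use its flow to present the groupoid as a mapping torus. No theorem of \cite{FI} is needed below, but both halves of this picture have analogues in our construction:
\begin{enumerate}[(i)]
\item \emph{Commutation comes from centrality}. Every section of the Lie algebroid of a bundle of tori is central. So a frame along the orbits of a torus action can be turned at will over the orbit space, and its fields still commute.
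\item \emph{The space is a mapping torus} of a map which matches two such frames.
\end{enumerate}
The new point is to use in (ii) a null-homotopic self-embedding of $\Tt^k\times D^2$, in place of an automorphism. The tori then disappear from the topology of the mapping torus, while the frame survives:

\begin{thm}
\label{thm:circle}
For every $k\geq 1$, there is a commuting $k$-frame on $\Ss^1\times D^{k+2}$ tangent to the boundary. Moreover, $\rank(\Ss^1\times\Ss^n)=n-1$ for all $n\geq 2$.
\end{thm}

Turiel and Viruel \cite{TV} showed that the rank of a product can exceed the sum of the ranks. By Theorem \ref{thm:circle} with $n$ even, the excess can be arbitrarily large.

From this frame we build a local modification which removes two singular orbits \emph{of the same sign}. It has the following consequence, which contains the existence part of Theorem \ref{thm:two}.

\begin{thm}
\label{thm:bundle}
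Let $M\to B$ be a principal $\Tt^r$-bundle, $r\geq1$, over a closed connected manifold of even dimension at least $2r+4$. If $\chi(B)$ is even and non-negative, then $\rank M\geq r+1$.
\end{thm}

Several other ingredients have a history. Passing from one local torus action to another is the idea behind the polarized T-structures of Gromov \cite{Gromov} and Cheeger--Gromov \cite{CG}, who also used nested solid tori to put such a structure on $\RR^3$. Lemma \ref{lem:shift} is a smooth form of Mather's trick \cite{Mather}, and mapping tori of self-embeddings appear in Huang's construction of Liouville domains \cite{Huang}. Our local modification is a plug, in the spirit of Wilson \cite{Wilson}.

Section \ref{sec:frames} sets up the rules for gluing commuting frames. In Section \ref{sec:tori} we study mapping tori of embeddings, prove Theorem \ref{thm:circle}, and extend its first part from the circle to all odd spheres. Section \ref{sec:singular} is about removing singularities, and contains the proofs of Theorems \ref{thm:bundle}, \ref{thm:two} and \ref{thm:main}, in this order. For collars, the disc theorem and indices of vector fields, see \cite{Hirsch}.

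\section{Commuting frames}
\label{sec:frames}

\subsection{Background and conventions}

Everything is $C^\infty$. We write $D^n$ for the closed unit disc and $\tau=(\tau_1,\dots,\tau_k)$ for the coordinate vector fields on $\Tt^k$. A vector field on one factor of a product is regarded as a vector field on the product, and keeps its name.

\begin{defn}
A commuting frame on a compact manifold $X$ is \emph{collared} if, on some collar $\partial X\times[0,1)$, it is given by a frame on the factor $\partial X$.
\end{defn}

Equivalently, the frame is tangent to $\partial X$ and commutes with an inward pointing vector field defined near $\partial X$. If $X=F\times D^l$ with $F$ closed, uniqueness of collars allows us to assume that the collar is the radial one, and we always do so.

Our gluings will create corners. Each of them has a neighborhood $C\times S$, where $C$ is a closed manifold and $S$ is a neighborhood of the vertex in a plane sector of angle $\pi/2$ or $3\pi/2$. There the frame will be a frame on $C$, and it will be collared along the adjacent faces, by collars that extend the coordinate directions of $S$. Rounding $S$ then gives a smooth manifold with a collared frame. This is always understood. For example, a collared frame on $X$ gives one on $X\times W$ for any compact $W$.

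We will also use the Poincar\'e--Hopf theorem, together with Hopf's converse. Let $W$ be compact and connected, of dimension at least $2$, and let a nowhere vanishing vector field be given near $\partial W$. All its extensions to $W$ with isolated zeros have the same total index, which equals $\chi(W)$ if the field is tangent to $\partial W$. Some extension has at most one zero, and if the total index vanishes then some extension has none.

\subsection{Switching between frames}

The following lemma makes precise principle (i) of the Introduction.

\begin{lem}
\label{lem:switch}
Let $\eta_1,\dots,\eta_r$ be commuting vector fields on a manifold $U$, and call a function \emph{invariant} if they all annihilate it.
\begin{enumerate}[(i)]
\item Any two linear combinations of the $\eta_i$ with invariant coefficients commute.
\item Assume that the $\eta_i$ are everywhere independent and that $r>k$. Let $\xi$ and $\xi'$ be $k$-frames made of constant linear combinations of the $\eta_i$. Then there is a smooth path $\gamma$ of such frames with $\gamma(0)=\xi$ and $\gamma(1)=\xi'$. For any invariant function $\rho:U\to[0,1]$, the frame $\gamma(\rho)$ is a commuting $k$-frame.
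\end{enumerate}
\end{lem}

\begin{proof}
For invariant $f$ and $g$ we have $[f\eta_i,g\eta_j]=fg[\eta_i,\eta_j]=0$, which proves (i). Part (ii) follows, because the $r\times k$ matrices of rank $k$ form a connected open set when $r>k$.
\end{proof}

In the situation of (ii) we say that we \emph{switch} from $\xi$ to $\xi'$ by means of $\rho$.

\subsection{Examples of commuting frames}

\begin{ex}[Joins]
\label{ex:join}
Let $\xi$ be a commuting frame on $\Ss^{a-1}$. Write the points of $\Ss^{2a-1}$ as $(x_1,x_2)\in\RR^a\times\RR^a$, and put $r_i=|x_i|$. Letting $\xi$ act on $x_i/r_i$, we get a commuting frame $\xi^i$ on $\{r_i>0\}$ which annihilates $r_1$ and $r_2$. Where both are defined, the fields of $\xi^1$ and $\xi^2$ commute and are jointly independent. Fix a function $\mu:[0,1]\to[0,1]$ equal to $0$ on $[0,\frac14]$ and to $1$ on $[\frac12,1]$. Then
\[ \bar\xi:=\mu(r_1)\,\xi^1+\mu(r_2)\,\xi^2 \]
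is a commuting frame on $\Ss^{2a-1}$. It equals $\xi^1$ where $r_2\le\frac14$, and $\xi^2$ where $r_1\le\frac14$.
\end{ex}

\begin{ex}[Inserting a torus]
\label{ex:insert}
Let $F$ be closed, and let $\xi$ be a collared commuting $k$-frame on $F\times D^l$. Since $\Tt^k$ embeds in $\RR^{k+1}$, for $s\geq k+1$ we can fix an embedding $\Tt^k\times\RR^{s-k}\subset\Int D^s$. On $F\times D^l\times\Tt^k\times\RR^{s-k}$ the $2k$ fields of $\xi$ and $\tau$ commute and are independent. Switch from $\xi$ to $\tau$ by means of a compactly supported function on $\RR^{s-k}$ which equals $1$ on $D^{s-k}$. The result is a collared commuting $k$-frame on $F\times D^l\times D^s$ which equals $\tau$ on
\[ F\times D^l\times\Tt^k\times D^{s-k}. \]
\end{ex}

\section{Mapping tori}
\label{sec:tori}

\subsection{Mapping tori of embeddings}

Let $E_i$, $i\in\Zz/p$, be compact manifolds of the same dimension, and let $f_i:E_i\to\Int E_{i+1}$ be embeddings. Their \emph{mapping torus} is the compact manifold
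\[ X(f_1,\dots,f_p):=\Big(\bigsqcup_i E_i\times[0,1]\Big)\Big/\ (x,1)\sim(f_i(x),0)\quad (x\in E_i), \]
with its corners rounded. It is unchanged by a cyclic permutation of the $f_i$.

\begin{lem}
\label{lem:shift}
If $p\geq2$, then $X(f_1,f_2,f_3,\dots,f_p)$ is diffeomorphic to $X(f_2\circ f_1,f_3,\dots,f_p)$.
\end{lem}

\begin{proof}
Identify $E_2$ with its image in $E_3$. The second and third blocks form the region $(E_2\times[-1,0])\cup(E_3\times[0,1])$ of $E_3\times\RR$. After tilting the wall $\partial E_2\times[-1,0]$ and rounding its two edges, this region becomes
\[ \{(x,t): -h(x)\le t\le 1\}, \]
where $h:E_3\to[0,1]$ is smooth, equal to $1$ on $E_2$ and to $0$ near $\partial E_3$. Map each interval $[-h(x),1]$ onto $[0,1]$ by a diffeomorphism which depends smoothly on $x$ and is a translation near each end. This identifies the region with $E_3\times[0,1]$. It does not move the top face, and it turns the attaching map of the first block into $f_2\circ f_1$.
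\end{proof}

\subsection{Thickened circles}

\begin{prop}
\label{prop:circle}
For every $k\geq1$, there is a collared commuting $k$-frame on $\Ss^1\times D^{k+2}$.
\end{prop}

\begin{proof}
Let $E=\Tt^k\times D^2$, with coordinates $(\theta_1,\dots,\theta_k,z)$, and let $\psi=\arg z$. Fix a closed arc $I\subset\Ss^1$ and an embedding $(\iota_1,\iota_2):D^2\to I\times[\frac13,\frac23]$. Define an embedding $j:E\to\Int E$ by
\[ j(\theta_1,\dots,\theta_k,z)=\big(\iota_1(z),\theta_1,\dots,\theta_{k-1},\ \iota_2(z)e^{i\theta_k}\big). \]
Composing $(\iota_1,\iota_2)$ with a reflection if necessary, we may assume that $j$ preserves orientation. This map has two properties:
\begin{enumerate}[(a)]
\item it carries $\tau$ to $\tau':=(\tau_2,\dots,\tau_k,\partial_\psi)$;
\item its $k$-th iterate has image in $I^k\times\{|z|\le\frac23\}$.
\end{enumerate}
Let $X=X(j,\dots,j)$, with $k$ blocks. We use (a) to put a frame on $X$, and (b) to identify $X$.

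On the part of $E\times[0,1]$ where $z\ne0$, the $k+1$ fields $\tau_1,\dots,\tau_k,\partial_\psi$ commute and are independent, and functions of $(|z|,t)$ are invariant. Choose such a function $\rho$ which equals $1$ near $\{\frac13\le|z|\le\frac23,\ t=0\}$, is supported in $\{\frac14<|z|<\frac34,\ t<\frac12\}$, and does not depend on $t$ for small $t$. Switch from $\tau$ to $\tau'$ by means of $\rho$. We obtain a commuting $k$-frame on $E\times[0,1]$, tangent to the slices $E\times\{t\}$. It equals $\tau$ near $E\times\{1\}$ and near $\partial E\times[0,1]$, and it equals $\tau'$ near $j(E)\times\{0\}$.

By (a), the frames on consecutive blocks fit together smoothly. Near the corner $\partial E\times\{0\}$ the frame is $\tau$, and near the corner $j(\partial E)\times\{0\}$ it is $\tau'$. In both cases it generates a free $\Tt^k$-action which preserves the adjacent faces. Hence the corners can be rounded as in Section \ref{sec:frames}, and $X$ has a collared commuting $k$-frame.

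By (b), there is a closed ball $B\subset\Int E$ with $j^k(E)\subset\Int B$. Write $j^k=i\circ g$, where $g:E\to\Int B$ and $i$ is the inclusion. Lemma \ref{lem:shift} gives
\[ X\cong X(j^k)\cong X(g,i)=X(i,g)\cong X(g\circ i). \]
The last manifold is the ball $B\times[0,\frac12]$ with the $1$-handle $B\times[\frac12,1]$ attached. It is orientable, so it is diffeomorphic to $\Ss^1\times D^{k+2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:circle}]
The first assertion has just been proved. Restricting to the boundary, with $k=n-1$, gives $\rank(\Ss^1\times\Ss^n)\geq n-1$. By \cite{CR}, a closed orientable $(n+1)$-manifold with a locally free $\RR^n$-action is a torus bundle over a torus, and is therefore aspherical. For $n\geq2$ this excludes $\Ss^1\times\Ss^n$.
\end{proof}

\subsection{Thickened odd spheres}

The same way of attaching a thin block to a thick one lets us pass from the circle to any odd sphere. It will matter that the thickening grows slowly with the dimension.

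\begin{prop}
\label{prop:odd}
Let $a$ be even, with $2\le a\le 2^e$, and let $L=e(k+1)+1$. Then there is a collared commuting $k$-frame on $\Ss^{a-1}\times D^L$.
\end{prop}

\begin{proof}
For $a=2$ this follows from Proposition \ref{prop:circle}, on multiplying by a disc. We argue by induction on $e$, and assume $a\geq4$. Write $a=a_1+a_2$, with $a_i$ even and $2\le a_i\le2^{e-1}$, and put $l=L-k-1$. The sphere $\Ss^{a-1}$ is the union of
\[ Y_1=\Ss^{a_1-1}\times D^{a_2}\quad\text{and}\quad Y_2=D^{a_1}\times\Ss^{a_2-1} \]
along $P=\Ss^{a_1-1}\times\Ss^{a_2-1}$. By induction, each $\Ss^{a_i-1}\times D^l$ has a collared commuting $k$-frame. From these we get:
\begin{enumerate}[(a)]
\item a collared commuting $k$-frame $\zeta$ on $\Ss^{a_1-1}\times D^{l+1}$. Prolonging the collar, we extend it to $\Ss^{a_1-1}\times\RR^{l+1}$. If $y$ is the coordinate on $\RR^{l+1}$, then $\zeta$ annihilates $|y|$ where $|y|\geq1$;
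\item a collared commuting $k$-frame $\eta$ on $\Ss^{a_2-1}\times D^L$, and an embedding $\Tt^k\times\RR^{l+1}\subset\Int D^L$, such that $\eta=\tau$ on $\Ss^{a_2-1}\times\Tt^k\times\RR^{l+1}$. This is Example \ref{ex:insert} with $s=k+1$.
\end{enumerate}

Put the frame $\eta$ on $Y_2\times D^L$. Let $P\times[0,1)$ be the radial collar of $Y_2$, with coordinate $t$. On
\[ P\times[0,1)\times\Tt^k\times\RR^{l+1}\ \subset\ Y_2\times D^L \]
we have $\eta=\tau$, and the $2k$ fields of $\tau$ and $\zeta$ commute and are independent. Switch from $\tau$ to $\zeta$ by means of $\rho=\rho'(t)\rho''(|y|)$, where both factors have compact support, $\rho'=1$ near $0$, and $\rho''=1$ on $[0,2]$. This function is invariant, by (a). The new frame equals $\zeta$ near $P\times\{0\}\times\Tt^k\times D^{l+1}$.

Now choose a closed $k$-disc $\Delta\subset\Tt^k$, and let $D'\subset\Int D^L$ be the disc obtained by rounding $\Delta\times D^{l+1}$. Put the frame $\zeta$ on $Y_1\times D'$. The two frames fit together smoothly on
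\[ X=(Y_1\times D')\cup(Y_2\times D^L)\ \subset\ \Ss^{a-1}\times D^L. \]
Near the corner $P\times\partial D'$ the frame is $\zeta$, and near the corner $P\times\partial D^L$ it is $\eta$. In both cases it is tangent to the corner and independent of the two normal coordinates. So $X$ has a collared commuting $k$-frame.

By the disc theorem, we may assume that $D'$ is concentric with $D^L$. Tilting the wall $P\times(D^L\setminus\Int D')$ and rounding turns $X$ into $\{(p,w):|w|\le h(p)\}$, for a smooth positive function $h$ on $\Ss^{a-1}$. Hence $X\cong\Ss^{a-1}\times D^L$.
\end{proof}

\section{Removing singularities}
\label{sec:singular}

\subsection{Singularities of even index}

Let $\xi$ be a commuting $(k-1)$-frame on a closed manifold $F$, and let $Y$ be a vector field on a manifold $O$. The $k$ fields $(\xi,Y)$ on $F\times O$ commute, and they are independent except over the zeros of $Y$. Zeros of opposite indices can be cancelled by changing $Y$ alone. If we allow all $k$ fields to change, more is possible.

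\begin{prop}
\label{prop:plug}
Let $k,l\geq2$. Let $F$ be a closed manifold with a commuting $(k-1)$-frame $\xi$, and assume that $F\times D^l$ has a collared commuting $k$-frame. Let $O$ be a connected manifold without boundary, of even dimension $N\geq l+k$. Let $Y$ be a vector field on $O$ with finitely many zeros, whose total index is an even number $2c\geq0$. Then $F\times O$ has a commuting $k$-frame which equals $(\xi,Y)$ outside a compact set.
\end{prop}

No relation is assumed between $\xi$ and the frame on $F\times D^l$.

\begin{proof}
Put $s=N-l+1\geq k+1$, and view $\Ss^N$ as the boundary of $D^l\times D^s$. Let
\[ R=\Ss^{l-1}\times\Tt^k\times\tfrac12D^{s-k}\subset\Ss^N,\qquad Q=\Ss^N\setminus\Int R. \]
Restricting the frame of Example \ref{ex:insert} to the boundary, we get a commuting $k$-frame $\zeta$ on $F\times\Ss^N$ which equals $\tau$ near $F\times R$. The manifold $R$ is connected, and $\chi(R)=\chi(\partial R)=0$ because of the factor $\Tt^k$. Since $N$ is even, it follows that
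\[ \chi(Q)=2. \]

Choose a closed ball $W\subset O$ whose interior contains the zeros of $Y$. Form the connected sum of $W$ with $c$ copies of $\Ss^N$, using in each copy a small ball in $\Int R$. This does not change $W$, and it exhibits $W$ as the union of $c$ copies of $Q$ and of the connected manifold
\[ W_0=W\,\#\,R\,\#\cdots\#\,R. \]

Consider the vector field near $\partial W_0$ which equals $Y$ near $\partial W$ and $\tau_1$ near each copy of $\partial R=\partial Q$. Extend it to all of $W$, with isolated zeros. The total index is $2c$. Since $\tau_1$ is tangent to $\partial Q$, each copy of $Q$ contributes $\chi(Q)=2$, so $W_0$ contributes $0$. Hence the field has a nowhere vanishing extension $Y'$ to $W_0$.

Put the commuting frame $(\xi,Y')$ on $F\times W_0$. Near each copy of $F\times\partial R$ it equals $(\xi,\tau_1)$. There the $2k-1>k$ fields of $\xi$ and $\tau$ commute and are independent, and the radius of $D^{s-k}$ is invariant. So we can switch to $\tau$ as we approach $F\times\partial R$. The frame now extends by $\zeta$ over each copy of $F\times Q$, and by $(\xi,Y)$ outside $F\times W$.
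\end{proof}

\subsection{Principal torus bundles}

\begin{proof}[Proof of Theorem \ref{thm:bundle}]
Let $k=r+1$, and let $\xi$ be the commuting $r$-frame which generates the torus action. Choose a vector field $Y$ on $B$ with isolated zeros, all contained in the interior $O$ of a closed ball. Trivialize the bundle near this ball, and choose a principal connection which is the trivial one over $O$. The horizontal lift of $Y$ commutes with $\xi$, and is independent of it except over the zeros of $Y$. On $\Tt^r\times O$ these $k$ fields are just $(\xi,Y)$.

By Proposition \ref{prop:circle}, $\Tt^r\times D^{k+2}$ has a collared commuting $k$-frame. Since $\dim B\geq2r+4=(k+2)+k$, and $Y$ has total index $\chi(B)$, Proposition \ref{prop:plug} applies with $F=\Tt^r$. It yields a commuting $k$-frame on $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
The conditions on $m$ are necessary by \cite{Adams} and \cite{Lima}. If $m=4p+3$ with $p\geq1$, the base $\mathbb{CP}^{2p+1}$ of the Hopf fibration has dimension $4p+2\geq6$ and Euler characteristic $2p+2$. So Theorem \ref{thm:bundle} applies with $r=1$.
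\end{proof}

\subsection{Singularities of index one}

For the join $\bar\xi$ of Example \ref{ex:join}, even a single zero of index one can be removed. The reason is that the singular set, a copy of $\Ss^{2a-1}$, can be perturbed into two copies of $\Ss^{a-1}$.

\begin{prop}
\label{prop:fill}
Let $k,l\geq2$. Let $\xi$ be a commuting $(k-1)$-frame on $F=\Ss^{a-1}$, and assume that $F\times D^l$ has a collared commuting $k$-frame. Let $d$ be even, with
\[ d\geq k+2\quad\text{and}\quad a+d\geq l+k, \]
and let $Z$ be a nowhere vanishing vector field on $\Ss^{d-1}$. Then $\Ss^{2a-1}\times D^d$ has a collared commuting $k$-frame whose restriction to the boundary is $(\bar\xi,Z)$.
\end{prop}

\begin{proof}
Note that $a$ is even, since $F$ has a nowhere vanishing vector field. Write $G=\Ss^{2a-1}$. We keep the notation of Example \ref{ex:join}, and let $F_1=\{x_2=0\}$ and $F_2=\{x_1=0\}$ be the two copies of $F$ in $G$.

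\smallskip
(i) \emph{Commuting fields which are singular along two copies of $F$.}
Fix an embedding $\Tt^k\times\RR\times\RR^{d-k-1}\subset\Int D^d$, with coordinates $(\theta,t,u)$, and put
\[ K=\{|t|\le2,\ |u|\le2\},\qquad K'=\{|t|\le1,\ |u|\le1\},\qquad H=\Int D^d\setminus K. \]
The torus has codimension at least $2$, so $H$ is connected. The complement in $D^d$ of an open tube around $K$ is also connected, and has Euler characteristic $1$. Hence we can extend $Z$ to $D^d$ so that it is independent of the radius near the boundary, equals $\tau_1$ near $K$, and has a single zero $w_0\in H$, of index $1$.

On $G$ consider the vector field
\[ Y_0=e^{-1/r_1^2-1/r_2^2}\,\big(\mu(r_1)\,\xi^2_1-\mu(r_2)\,\xi^1_1\big). \]
The exponential factor is flat along $F_1\cup F_2$, so $Y_0$ extends smoothly by zero there. It commutes with $\bar\xi$, by Lemma \ref{lem:switch}(i). It is independent of $\bar\xi$ away from $F_1\cup F_2$, because $\mu(r_1)^2+\mu(r_2)^2>0$.

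Let $\kappa$ be a function on $D^d$ which equals $1$ near $w_0$ and is supported in a small ball in $H$. The $k$ vector fields
\begin{equation}
\label{eq:singular}
(\bar\xi,\ \kappa Y_0+Z)
\end{equation}
on $G\times D^d$ commute and have the required form near the boundary. They are independent except along $(F_1\cup F_2)\times\{w_0\}$.

\smallskip
(ii) \emph{A passage from $F_1$ to $F_2$.}
We now change \eqref{eq:singular} inside $G\times K$, where it equals $(\bar\xi,\tau_1)$. There the $2k-1$ fields of $\bar\xi$ and $\tau$ commute and are independent, and functions of $(r_1,r_2,t,u)$ are invariant. Let $\gamma$ be a path of frames from $(\bar\xi,\tau_1)$ to $\tau$, as in Lemma \ref{lem:switch}.

Choose a function $\beta(t,u)$ supported in $\Int K$ and equal to $1$ near $K'$. Choose a function $\lambda$ equal to $1$ on $[0,\frac18]$ and to $0$ on $[\frac15,\infty)$. Both take values in $[0,1]$. Put
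\[ \rho_1=\beta\cdot\big(1-\lambda(r_2)\lambda(|u|)\big),\qquad \rho_2=\beta\cdot\big(1-\lambda(r_1)\lambda(|u|)\big). \]
The commuting frames $\eta^i=\gamma(\rho_i)$ agree with \eqref{eq:singular} near $G\times\partial K$.

Next, consider the rotations of $G$
\[ A_\varphi(x_1,x_2)=(x_1\cos\varphi-x_2\sin\varphi,\ x_1\sin\varphi+x_2\cos\varphi). \]
Choose $\varphi(t)$ equal to $0$ for $t\le-\frac12$ and to $\pi/2$ for $t\geq\frac12$. The diffeomorphism
\[ \Phi(p,\theta,t,u)=(A_{\varphi(t)}p,\theta,t,u) \]
preserves $\tau$. Define a frame on $G\times K$ by
\[ \eta=\begin{cases}
\Phi_*\eta^1&\text{over }K',\\
\eta^1&\text{over }K\setminus K',\text{ where }t\le0,\\
\eta^2&\text{over }K\setminus K',\text{ where }t\geq0.
\end{cases} \]
These definitions agree near the places where they meet:
\begin{itemize}
\item Where $|u|\geq\frac15$ we have $\eta^1=\eta^2$. If in addition $\beta=1$, then both equal $\tau$, and so does $\Phi_*\eta^1$. This takes care of $\{t=0\}\setminus K'$ and of the face $|u|=1$ of $K'$.
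\item Near the face $t=-1$ of $K'$, the map $\Phi$ is the identity.
\item Near the face $t=1$ of $K'$ we have $\beta=1$, and $\Phi$ acts by $A_{\pi/2}(x_1,x_2)=(-x_2,x_1)$. So $\Phi$ carries $\rho_1$ to $\rho_2$. Where $\rho_1=1$ the frame $\eta^1$ is $\tau$. Where $\rho_1<1$ we have $r_2<\frac15$, and $\Phi$ carries $\bar\xi=\xi^1$ to $\xi^2=\bar\xi$. In both cases $\Phi_*\eta^1=\eta^2$.
\end{itemize}
Thus $\eta$ is a smooth commuting $k$-frame. We replace \eqref{eq:singular} by $\eta$ on $G\times K$. The singular set is unchanged.

\smallskip
(iii) \emph{A product region containing the singular set.}
Let $V=\{v\in\RR^a:|v|<\frac18\}$, and define open embeddings
\[ e_\varphi:F\times V\to G,\qquad e_\varphi(x,v)=A_\varphi\big(\sqrt{1-|v|^2}\,x,\ v\big). \]
The images of $e_0$ and $e_{\pi/2}$ are disjoint neighborhoods of $F_1$ and $F_2$. Let
\[ \Pi=\{|t|\le2,\ |u|<\tfrac18\}\subset K. \]
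Form a connected $d$-manifold $O'=H_1\cup\Pi\cup H_2$ from two copies of $H$, by attaching the end $t=-2$ of $\Pi$ to $H_1$, and the end $t=2$ to $H_2$, in the way these ends are attached to $H$ inside $D^d$. There is a natural local diffeomorphism $\varpi:O'\to\Int D^d$. The function $\varphi(t)$ on $\Pi$ extends smoothly to $O'$, by $0$ on $H_1$ and by $\pi/2$ on $H_2$.

Put $O=V\times O'$. The map
\[ F\times O\to G\times D^d,\qquad (x,v,o)\mapsto\big(e_{\varphi(o)}(x,v),\ \varpi(o)\big), \]
is an injective local diffeomorphism, and its image contains the singular set. In these coordinates our $k$ fields have the form $(\xi,Y)$, for a vector field $Y$ on $O$:
\begin{itemize}
\item Over $\Pi$ the relevant function $\rho_i$ vanishes, so the fields are $(\xi,\tau_1)$.
\item Over $H_i$ they are $(\xi,\kappa Y_0+Z)$. Here $Y_0$ is a vector field on $V$ which is tangent to the spheres $|v|=\mathrm{const}$ and vanishes only at $v=0$. Such a field is homotopic on $V\setminus\{0\}$ to the radial one, through nowhere vanishing fields, so its zero has index $1$.
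\end{itemize}
Therefore $Y$ has exactly two zeros, one over each $H_i$, and both have index $1$. The manifold $O$ is connected and has even dimension $a+d\geq l+k$. So Proposition \ref{prop:plug} removes the singular set, by a change with compact support in $F\times O$.
\end{proof}

\subsection{Spheres of large rank}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $k=1$ we have the Hopf flow, and the case $k=2$ is contained in Theorem \ref{thm:two}. Let $k\geq3$, and assume the result for $k-1$. Put
\[ a=2^{k-1}\lfloor n/2\rfloor,\qquad b=2^{k-1}\lceil n/2\rceil, \]
so that $m+1=2a+2b$ and $a\le b\le2a$. Since $\lfloor n/2\rfloor\geq2^{k-2}$, the spheres $\Ss^{a-1}$ and $\Ss^{b-1}$ carry commuting $(k-1)$-frames $\xi$ and $\sigma$. Decompose
\[ \Ss^m=\big(\Ss^{2a-1}\times D^{2b}\big)\ \cup\ \big(\Ss^{2a-1}\times\Ss^{2b-1}\times[0,1]\big)\ \cup\ \big(D^{2a}\times\Ss^{2b-1}\big). \]

We claim that Proposition \ref{prop:fill} applies to the two outer pieces. Let $(c,c')$ be $(a,b)$ or $(b,a)$, and let $e=\lceil\log_2c\rceil$. By Proposition \ref{prop:odd}, for $F=\Ss^{c-1}$ we can take $l=e(k+1)+1$. With $d=2c'$, the inequalities to be checked are
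\[ 2c'\geq k+2\quad\text{and}\quad c+2c'\geq(e+1)(k+1). \]
The first holds because $c'\geq2^{2k-3}$. For the second, $c\geq2^{2k-3}$ gives $e\geq2k-3\geq3$, so $k+1\le(e+5)/2$. As $2c'\geq c$, it is enough to show that
\[ 4c\geq(e+1)(e+5). \]
Recall that $c$ is a multiple of $4$. If $e=3$ then $c=8$, and both sides equal $32$. If $e=4$ then $c\geq12$, and $48\geq45$. If $e\geq5$ then $4c>2^{e+1}\geq(e+1)(e+5)$. This proves the claim.

We obtain collared commuting $k$-frames on the outer pieces, with boundary values $(\bar\xi,\bar\sigma_1)$ and $(\bar\sigma,\bar\xi_1)$. On the middle piece, the $2k-2>k$ fields of $\bar\xi$ and $\bar\sigma$ commute and are independent. So we can switch from one boundary value to the other, by means of a function on $[0,1]$ which equals $0$ near $0$ and $1$ near $1$. This gives a commuting $k$-frame on $\Ss^m$.
\end{proof}

\begin{rem}
If $\xi$ is a commuting $k$-frame and $2p\le k$, then $\xi_1\wedge\xi_2+\dots+\xi_{2p-1}\wedge\xi_{2p}$ is a Poisson structure of constant rank $2p$. So the spheres in Theorem \ref{thm:main} carry regular Poisson structures of every even rank up to $k$. The remaining fields $\xi_{2p+1},\dots,\xi_k$ preserve the Poisson structure and are nowhere tangent to its leaves, like the Reeb field of a cosymplectic manifold.
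\end{rem}

\end{document}
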